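# Hermite interpolation for curves in projective space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Larson and Vogt determined how many general points a Brill–Noether curve passes through. We show that in characteristic zero, apart from finitely many triples $(d,g,r)$, the points may be replaced by general arcs of arbitrary lengths. For $r\ge4$ and in any characteristic, we also construct curves with this property whenever $\rho\ge-3g+c(r)$. This range is optimal up to the constant.

## 1. Introduction

Polynomial interpolation has two classical forms. Waring and Lagrange prescribed values at distinct points, while Hermite also prescribed derivatives. The first form has a well-understood analogue for curves of degree $d$ and genus $g$ in $\mathbb P^r$. Put
$$\rho=(r+1)d-rg-r(r+1),\qquad \chi(d,g)=(r+1)d-(r-3)(g-1).$$
When $\rho\ge0$, a unique family of nondegenerate curves dominates $M_g$. It has dimension $\chi(d,g)$, and its members are called *BN-curves*.

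A bundle $E$ *satisfies interpolation* if $H^1(E)=0$ and $h^0(E(-D))\,h^1(E(-D))=0$ for general effective $D$ of every degree. Following work of Sacchiero, Stevens, Atanasov–Larson–Yang [ALY] and others, Larson and Vogt proved:

**Theorem** ([LV, Theorem 1.4]). *The normal bundle of a general BN-curve satisfies interpolation, unless $(d,g,r)$ is one of $(5,2,3)$, $(6,4,3)$, $(6,2,4)$, $(7,2,5)$, $(10,6,5)$, or the characteristic is $2$, $g=0$, and $d\not\equiv1\pmod{r-1}$.*

**Question.** Can derivatives be prescribed as well? Is the hypothesis $\rho\ge0$ needed?

An *arc of length $m$* is a subscheme of $\mathbb P^r$ isomorphic to $\operatorname{Spec}K[t]/(t^m)$. Containing a given arc imposes $(r-1)m$ conditions on a curve.

**Theorem 1.1.** *In characteristic zero, the following holds for all but finitely many $(d,g,r)$ with $r\ge3$ and $\rho\ge0$. There is a smooth BN-curve containing general arcs of lengths $m_1,\dots,m_s$ if and only if*
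$$(r-1)\sum m_i\le\chi(d,g).$$

Necessity is a dimension count. Sufficiency follows from $H^1(N_C(-\sum m_ip_i))=0$, and the hardest case is that in which all the $p_i$ coincide.

**Definition 1.2.** A bundle $E$ on a smooth curve is *Hermite* if $H^1(E)=0$ and, for a general point $p$ and all $n\ge0$, we have $H^0(E(-np))=0$ or $H^1(E(-np))=0$.

By semicontinuity, a Hermite bundle satisfies interpolation. Theorem 1.1 follows from our first main theorem.

**Theorem 1.3.** *Let $C\subset\mathbb P^r$ be a general BN-curve, with $r\ge3$. Then $N_C$ is Hermite in each of the following cases:*

1. *The characteristic is zero and $r\ge64$.*
2. *We have $d\ge r^5$, and either $g\ge1$ or the characteristic is not $2$.*

Our second main theorem removes the Brill–Noether hypothesis.

**Theorem 1.4.** *For $r\ge4$ there is a constant $c(r)$, bounded by a polynomial in $r$, with the following property. In any characteristic, if $g\ge1$ and $\chi(d,g)\ge c(r)$, then there is a smooth nondegenerate curve of degree $d$ and genus $g$ in $\mathbb P^r$ whose normal bundle is Hermite.*

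Since $\chi=\rho+3g-3+r^2+2r$, this reaches $\rho\ge-3g+O_r(1)$. Only the constant can be improved: for $g\ge2$ we have $\mathfrak{pgl}_{r+1}\subset H^0(N_C)$, so $H^1(N_C)=0$ forces $\chi\ge r^2+2r$.

Curves with $\rho<0$ have been constructed by Sernesi [S], Lopez [Lo] (down to about $-2g$ for large $r$) and Ballico [B]. Pflueger [P] gets close to $-3g$ with linear series that are not known to be embeddings. Those papers study dimensions and numbers of moduli, and not interpolation.

We do not determine the finite set of exceptions in Theorem 1.1. We expect that $N_C$ fails to be Hermite only in the cases listed by Larson and Vogt. We also do not find the best $c(r)$.

We use the degenerations and projections of [LV], together with three further ideas.

1. By smoothing nodes at different rates, we let the single divisor $np$ place degree on every component of a reducible curve. Twists of this kind appear in the work of Esteves and Medeiros [EM].
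2. Nonspecial curves then give an explicit problem about polynomials in two variables. We solve it by Terracini's tangent space argument.
3. A curve meets its image under a homology in a whole hyperplane section. These free intersections give arbitrarily long chains of curves with constant $\chi$.

### Structure of the paper

Section 2 contains preliminaries. Section 3 describes the basic degenerations and proves Theorem 1.3(2). Sections 4 and 5 prove Theorem 1.3(1), for nonspecial and special curves respectively. Section 6 proves Theorem 1.4.

## 2. Preliminaries

The ground field $K$ is algebraically closed, and $a=r-1$. A bundle is *natural* if $h^0h^1=0$, and *acyclic* if $h^0=h^1=0$.

Being Hermite amounts to finitely many vanishings. It is therefore an open condition, and each vanishing may be checked on its own specialization. We use two basic examples.

- In genus at most $1$, a bundle satisfying interpolation is Hermite, and so is its twist by any effective divisor. Indeed, $\mathcal O(np)$ is a general line bundle of degree $n$ for $n\ge1$.
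- In characteristic zero, every nonspecial line bundle is Hermite.

### 2.1. Modifications

We follow [LV, §3], except that all our modifications are positive. Thus $E[p\to\Lambda]\supset E$ allows a simple pole at $p$ in the directions $\Lambda\subset E|_p$.

For $z\in\mathbb P^r$, we write $[p\to z]$ for the modification of $N_C$ along the pointing subbundle $N_{C\to z}$. A *pair* is $[u\leftrightarrow v]=[u\to v][v\to u]$. For a nodal curve $X\cup Y$, we have $N_{X\cup Y}|_X=N_X[\to Y]$, the modification at each node towards the tangent line of $Y$ [HH]. The same holds for unramified maps.

A family of subspaces is *linearly general* if every fixed subspace is transverse to some member.

**Lemma 2.1.** *Let $E_0\subset E_1$ be natural bundles, with $E_1/E_0$ killed by the maximal ideal of a point. In any linearly general family of subspaces of $E_1/E_0$, some member defines a natural intermediate bundle.*

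*Proof.* This is clear if $h^1(E_0)=0$ or $h^0(E_1)=0$. Otherwise $h^0(E_0)=h^1(E_1)=0$, and we choose a member transverse to $H^0(E_1)\subset E_1/E_0$. ∎

**Lemma 2.2.** *Let $E$ be Hermite. For general points $q_i$, general directions $t_i$, and any integers $c_i$, the bundle $E[q_1\to t_1]\cdots[q_s\to t_s](\sum c_iq_i)$ is natural. It is Hermite if all $c_i\ge0$.*

*Proof.* Let the $t_i$ run cyclically through a general local frame at $p$, and specialize every $q_i$ to $p$. The limit, twisted by any multiple of $p$, is a general bundle between $E(lp)$ and $E((l+1)p)$ for some $l$. Apply Lemma 2.1. ∎

**Lemma 2.3.** *A bundle filtered by Hermite bundles, whose slopes all lie between the same two consecutive integers (inclusive), is Hermite.*

*Proof.* For some $n$, every graded piece has $H^1=0$ after twisting by $-np$, and $H^0=0$ after twisting by $-(n+1)p$. ∎

### 2.2. Twisting

Let $Z=X\cup Y\subset\mathbb P^r$ be nodal, with $X$ and $Y$ smooth and $X$ connected. Write $D=X\cap Y=q_1+\dots+q_s$, and assume
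$$H^1(N_X)=H^1(N_Z|_Y(-D))=0.$$
The kernel of $N_Z\to T^1_Z$ is an extension of $N_X$ by $N_Z|_Y(-D)$. Hence the Hilbert scheme is smooth at $Z$, and the nodes can be smoothed independently.

Let $F$ be a vector bundle on the universal deformation of $Z$, possibly depending on marked data that deform with $Z$.

**Lemma 2.4.** *Let $w_i$ be positive integers. Let $\mathcal L$ be any line bundle on $Z$ restricting to $\mathcal O_X(\sum w_iq_i)$ and $\mathcal O_Y(-\sum w_iq_i)$. For $p_0\in X\smallsetminus D$, and a general point $p$ on a general deformation $C$,*
$$h^i(C,F(-np))\le h^i(Z,F\otimes\mathcal L(-np_0)).$$
*In particular, if $F|_Y(-\sum w_iq_i)$ is acyclic and $F|_X(\sum(w_i-1)q_i)$ is Hermite, then $F$ is Hermite on $C$.*

*Proof.* Put $w=\prod w_i$. Choose a smoothing with local equations $xy=c_it^{w/w_i}$, where $Y=\{x=0\}$. The divisor $wY$ is Cartier, with local equation $x^{w_i}$. The bundle $\mathcal O(wY)$ is trivial on the generic fibre and has the stated restrictions to $X$ and $Y$. Its gluing at $q_i$ is proportional to $c_i^{-w_i}$, so every $\mathcal L$ occurs. Now use semicontinuity.

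For the last claim, restrict $F\otimes\mathcal L(-np_0)$ to $Y$. The kernel is $F|_X(\sum(w_i-1)q_i-np_0)$. ∎

We call the $w_i$ *weights*. In the situation of the last sentence of the lemma, we say that $Y$ is *absorbed*.

### 2.3. Joining two curves

**Lemma 2.5.** *Let $X$ and $Y$ be general, possibly marked, members of two components of Hilbert schemes of smooth curves. Suppose that, for general $D$ of degree $s$, both satisfy $H^1(N(-2D))=0$, and $N_Y(-D)$ is globally generated. Let $\phi_1,\dots,\phi_s$ lie in a finite set $\Phi\subset PGL_{r+1}$. Then we can choose $x_i\in X$ and $y_i=\phi_ix_i\in Y$, together with $X$ and $Y$, so that:*

1. *Each of $(X,x_i,\phi_i^{-1}T_{y_i}Y)$ and $(Y,y_i,\phi_iT_{x_i}X)$ satisfies any prescribed dense open condition on a curve with $s$ points and $s$ directions.*
2. *The curve $Y$ meets $\bigcup_{\phi\in\Phi}\phi X$ only at the $y_i$.*

*Proof.* By the vanishing, both spaces of curves with points and directions dominate the space of $s$ points with two directions at each. So the images of the two open sets meet.

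Now deform $Y$, keeping the $y_i$ fixed. Away from these points the evaluation map to $\mathbb P^r$ is smooth. A general deformation therefore meets a given curve nowhere else. ∎

## 3. Basic degenerations

### 3.1. One-secant lines

**Lemma 3.1.** *Let $Y$ be a union of $1$-secant lines $\overline{u_iy_i}$, with $u_i\in X$. Let $F$ be the normal bundle, modified and twisted away from $Y$, and let $F_X$ be the corresponding modification of $N_X$. With weights $2$, the bundle $F\otimes\mathcal L(-np_0)$ has the same cohomology as*
$$F_X[2u_1\to y_1][2u_2\to y_2]\cdots\left(\textstyle\sum u_i-np_0\right).$$

*Proof.* Compare [LV, Lemma 5.2]. On a line $L=\overline{uy}$ we have $N_Z|_L(-2u)\simeq\mathcal O\oplus\mathcal O(-1)^{a-1}$. Near $u$, the summand $\mathcal O$ is the normal direction to $Z$ inside the cone over $X$ with vertex $y$. On $X$, this direction is $N_{X\to y}(u)$. A section on $X$ extends over $L$, uniquely, exactly when its value at $u$ lies in this direction. ∎

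If $a$ of the points $u_i$ come together at $u$, their contribution specializes to the twist by $(a+2)u$.

### 3.2. Rational normal curves in hyperplanes

A *full secant* of $C$ is a general rational normal curve $R$ of degree $a$ through $r+1$ points of a general hyperplane section of $C$. Attaching it raises $(d,g)$ by $(a,r)$ and lowers $\rho$ by $1$. We use two facts [LV, Lemmas 5.7 and 5.8]:

- If $C$ is a BN-curve with $\rho\ge1$, then $C\cup R$ is a BN-curve.
- If $C$ is a general BN-curve, then $N_{C\cup R}|_R\simeq\mathcal O(r+2)^a$, unless $r$ is odd and $C$ is an elliptic normal curve.

**Lemma 3.2.** *Let $C$ be a general BN-curve of type $(d_0,g_0)$, with $d_0>r$ and $\rho\ge h$. Assume it is not an elliptic normal curve with $r$ odd. Let $R_i$ be full secants, and let $x_i\in R_i\cap C$. If*
$$N_C[\to R_1\cup\dots\cup R_h](2x_1+\dots+2x_h)$$
*is Hermite, then so is the normal bundle of a general BN-curve of type $(d_0+ha,\,g_0+hr)$.*

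*Proof.* Each partial union is a smooth point of the Hilbert scheme. Attaching the $R_i$ one at a time therefore shows that the whole union is a BN-curve. Absorb each $R_i$, with weight $3$ at $x_i$ and weight $1$ at its other nodes. ∎

As in [LV, Proposition 8.6], let $a$ of the $R_i$ pass through the same set $\Gamma$ of $r+1$ points. Their tangent directions form a basis of the normal space at each point of $\Gamma$. Their contribution therefore specializes to a twist by an effective divisor supported on $\Gamma$.

**Lemma 3.3.** *Let $R$ be a rational normal curve of degree $a$ in a hyperplane $H$. If the directions $t_1,t_2$ are not contained in $H$, then $N_R[q_1\to t_1][q_2\to t_2]\simeq\mathcal O(r+1)^a$.*

*Proof.* This bundle is an extension of $\mathcal O_R(H)(q_1+q_2)\simeq\mathcal O(r+1)$ by $N_{R/H}\simeq\mathcal O(r+1)^{a-1}$. ∎

### 3.3. Proof of Theorem 1.3(2)

For $g=0$ this is the theorem of [LV]. Otherwise write $g-1=uar+v$, with $0\le v<ar$.

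Peel off $ua$ full secants, and specialize them all to pass through the same set $\Gamma$. It remains to show that $N_{C_1}(\Delta)$ is Hermite. Here $C_1$ is a general BN-curve of type $(d-ua^2,1+v)$, and $\Delta\ge0$ is supported on $\Gamma$.

Degenerate $C_1$ to a general elliptic curve $A\supset\Gamma$ with $v$ rational curves attached, each at two general points and with general tangent directions.

- For $r\ge4$, use the curves of Lemma 3.3.
- For $r=3$, use twisted cubics. Their normal bundle $\mathcal O(5)^2$ becomes $\mathcal O(6)^2$, by Lemma 2.5.

Since $rg\le(r+1)d$, we have $ua^2\le(1-r^{-2})d$. Hence $\deg A\ge r^3-rv\ge r+2$. The union is a BN-curve, because the restriction of $T_{\mathbb P^r}$ to it has no $H^1$.

Absorb the rational curves. What remains is $N_A$, with general modifications and an effective twist. This is Hermite by the theorem of [LV] and Lemma 2.2. ∎

## 4. Nonspecial curves

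In Sections 4 and 5 the characteristic is zero. The next proposition is stated in the generality needed for Section 5. Its case $k=\ell=0$, $\Delta=0$ proves Theorem 1.3(1) for $d\ge g+r$.

**Proposition 4.1.** *Let $C\subset\mathbb P^r$ be a general nonspecial curve of genus $g$. Let $\bar C$ be its projection from $k\ge0$ general points of $C$, where $a'=a-k\ge14$. Let $\Delta\ge0$ be supported on these centres, on further general points, and (if $g\ge1$) on $r+1$ points of a general hyperplane section of $C$. Suppose that*
$$2g\ge a'\quad\text{or}\quad4g+2\ell\le a'(a'-2).$$
*Then $N_{\bar C}[u_1\leftrightarrow v_1]\cdots[u_\ell\leftrightarrow v_\ell](\Delta)$ is Hermite for general $u_i,v_i$.*

### 4.1. A problem about polynomials

Let $V_{a,b}$ be the space of polynomials $f(x,y)$ with $\deg_xf<b$ and $\deg_yf<a$. Write $f^\tau(x,y)=f(y,x)$. For $P\in\mathbb A^2$ and $\lambda\in K^\times$, consider two kinds of conditions:

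- A *simple block* is $f(P)=f^\tau(P)=0$.
- A *double block* is a simple block together with $df(P)=\lambda\,df^\tau(P)$.

Fix $g$ general double blocks and $\ell$ general simple blocks. Let $W\subset V_{a,b}$ be the space of solutions. Call $f$ *reduced* if $\gcd(f,f^\tau)$ is a power of $x-y$.

**Lemma 4.2.** *If $W$ contains a nonzero reduced polynomial, then $\dim W=ab-4g-2\ell$.*

*Proof.* The variety of pairs (blocks, $f\in W$) has dimension $3g+2\ell+\dim W$. Consider its image in $V_{a,b}$.

A general $f$ in the image is reduced, so it determines the points $P$ up to finitely many choices. It also determines each $\lambda$, except at those double blocks where $df=df^\tau=0$. If there are $g'$ of these, the image has dimension at least $3g+2\ell+\dim W-g'$. This proves the lemma when $g=0$.

In general, use generic smoothness and differentiate $f(P)=f^\tau(P)=0$. Every tangent vector $\dot f$ to the image satisfies $\dot f(P)=\lambda\dot f^\tau(P)$ at each double block. At the $g'$ special ones, both sides vanish.

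These $g+g'$ conditions are independent, by the case $g=0$ applied to the $g$ underlying simple blocks. Thus
$$3g+2\ell+\dim W-g'\le ab-g-g'.$$
The reverse inequality for $\dim W$ is automatic. ∎

**Lemma 4.3.** *Suppose $a\ge14$, and either $2g\ge a$ or $4g+2\ell\le a(a-2)$. Then $\dim W=\max(0,ab-4g-2\ell)$ for every $b\ge0$.*

*Proof.* Suppose $W\ne0$. Write a general $f\in W$ as $SG$, with $S$ symmetric and $G$ reduced. Say $S$ has degree $s-1$ in each variable. Then $G\in V_{\alpha,\beta}$, where $\alpha=a-s+1$ and $\beta=b-s+1$.

At a double block on $S$, the conditions reduce to $(G-\lambda G^\tau)(P)\,dS(P)=0$. Sort the blocks as follows:

- $g_1$ double blocks lie at singular points of $S$.
- $g_2$ other double blocks lie on $S$. Each imposes the single condition $G(P)=\lambda G^\tau(P)$.
- $\ell_1$ simple blocks lie on $S$.
- The remaining $g_3$ double blocks and $\ell_2$ simple blocks are blocks for $G$.

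In the coordinates $x+y$ and $xy$, the polynomial $S$ is a plane curve of degree $s-1$. By the plane case of [AH], it lies in a vector space of dimension
$$\sigma=\tbinom{s+1}2-3g_1-g_2-\ell_1+e\ge1.$$
Here $e=0$, except that $e=1$ for $(s,g_1)=(3,2)$ and $(5,5)$.

By Lemma 4.2, $G$ lies in a vector space of dimension
$$\gamma=\alpha\beta-4g_3-2\ell_2-g_2\ge1.$$
(A general condition $G(P)=\lambda G^\tau(P)$ is nontrivial on any nonzero space.)

Hence $\dim W\le\sigma+\gamma-1$. Put $t=\alpha+\beta$. Eliminating $\ell_1$ and using $\sigma\ge1$, we get
$$\dim W-(ab-4g-2\ell)\le g_2-2(g_1-e)-(s-1)(t-3).\tag{1}$$
We also have $g_2\le\alpha\beta-1$ and $g_2\le\binom{s+1}2-1=(s-1)(s+2)/2$.

Suppose $t\ge4$. If $s>t$, then $g_2\le t^2/4\le(s-1)(t-3)$. If $s\le t$, then $a\le2t-2$ gives $t\ge8$, and so $(s+2)/2\le t-3$. In both cases the right side of (1) is nonpositive.

Suppose $t\le3$. Then $|a-b|\le1$, $e=0$, $g_3=0$, and $g_2\le t-2$. If $2g\ge a$, the right side of (1) is at most $a-1-2g$ for $t=2$, and at most $3-2g$ for $t=3$. Both are negative.

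If instead $4g+2\ell\le a(a-2)$, the blocks are already independent on $V_{a,a-2}$, where $t\ge4$. They remain independent for larger $b$. ∎

### 4.2. Proof of Proposition 4.1

Degenerate $C$ to a rational normal curve with $g$ general $2$-secant lines and $d-g-r$ general $1$-secant lines [LV, Lemmas 5.1 and 5.4]. All marked points go to the rational normal curve, except that one point of the hyperplane section goes to a $2$-secant line.

After projection we have a curve $Z$ of the same kind, with central rational normal curve $X\subset\mathbb P^{a'+1}$. Apply Lemma 2.4, with general gluing, and with weights such that $\mathcal L(\Delta)$ has degree $-2$ on every line. We compute $H^1$ by Serre duality.

A section of a twist of $N_X^\vee$ is a family of hyperplanes containing the tangent lines of $X$. Evaluating the hyperplane at $x$ on the point $X(y)$ gives a polynomial
$$\Psi(x,y)=(x-y)^2f(x,y),\qquad f\in V_{a',b},$$
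where $b$ depends on the twist. The modification $[u\to v]$ imposes $f(u,v)=0$. So each pair imposes a simple block.

*Two-secant lines.* A line $L=\overline{uv}$ first imposes the simple block at $P=(u,v)$. On $L$, the dual bundle is $N_Z^\vee(2)|_L\simeq\mathcal O^2\oplus\mathcal O(1)^{a'-2}$. A section on $X$ extends over $L$, uniquely, exactly when its images in the quotient $\mathcal O^2$ at $u$ and $v$ agree up to the gluing constant.

To identify these images, use the quadrics containing $X\cup L$. Their bilinear forms are $B(X(x),X(y))=(x-y)^2f(x,y)$, where $f$ is symmetric and $f(P)=0$. They span the fibres of the conormal bundle at $u$ and $v$.

Pair the differential of such a quadric along $L$ with $X'(u)$ and $X'(v)$. This shows that its image in $\mathcal O^2$ is
$$(f_y(v,u),\,f_y(u,v)),$$
up to constants independent of $f$. By symmetry of $f$, this equals both $df(P)$ and $df^\tau(P)$. So the two quotient maps are $df(P)$ at $u$ and $df^\tau(P)$ at $v$. Thus $L$ imposes a general double block.

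*One-secant lines.* By Lemma 3.1, such a line requires $\varphi(\Psi(x,\cdot))$ to vanish to order $2$ at a general point, where $\varphi$ is a general linear functional. We claim this imposes $\min(2,\dim U)$ conditions on any space $U$ of polynomials $\Psi$.

In characteristic zero, it suffices to show that $\varphi(\Psi_1)/\varphi(\Psi_2)$ is nonconstant when $\Psi_1$ and $\Psi_2$ are independent. Otherwise a general $\varphi$ kills some member of the pencil $\Psi_1-c\Psi_2$. Some member would then have the form $A(x)B(y)$. This is impossible, since it is divisible by $(x-y)^2$.

By Lemma 4.3, all these conditions together have maximal rank. Hence every twist by $-np$ is natural. Finally, $H^1=0$ before twisting, because the bundle is a positive modification of $N_{\bar C}$. ∎

## 5. Special curves

Assume now that $r\ge64$ and $h_1=g-d+r\ge1$.

### 5.1. Reduction to few secants

Removing $h\ge h_1$ full secants leaves a nonspecial curve of genus $g_0=g-hr$ and degree $g_0+r+j$, where $j=h-h_1$. For $h=h_1$ we have $g_0=\rho+h_1$.

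Take the least $h\ge h_1$ for which $g_0<2r$. Then either $j=0$ and $g_0\ge h$, or $h\ge2$ and $g_0\ge r$. The case where $g_0=1$ and $r$ is odd is that of canonical curves of even genus, treated in §5.3.

In all other cases, apply Lemma 3.2. By the remarks following Lemmas 3.1 and 3.2, we may lower $h$ (but not below $2$) and $j$ by multiples of $a$. The cost is a twist by a divisor $\Delta$ as in Proposition 4.1. It remains to show that
$$F=N_C[\to R_1\cup\dots\cup R_h](2x_1+\dots+2x_h+\Delta)$$
is Hermite. Here $C$ is general of genus $g_0$ and degree $g_0+r+j$, with
$$1\le h\le r,\qquad h\le g_0<2r,\qquad0\le j<a,\qquad j=0\text{ if }h=1.$$

The slope of $F$ exceeds the degree of $N_{C\to p}(2\sum x_i+\Delta)$, for $p\in C$ general, by $T/a$, where
$$T=h(a+2)+4g_0+2j.$$
Write $T=a(b-1)+\nu$ with $1\le\nu\le a$. Then $h+1\le b\le h+13$.

### 5.2. Projection

We use the following specialization [LV, §7, in particular Lemmas 7.5 and 7.6]. Let $2\le n\le a$ with $n\equiv a\pmod2$. If $n=2$, assume that $C$ is not an elliptic normal curve. Then two nodes of a full secant $R$ can be sent to a general point $p$, so that $[\to R]$ specializes to
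$$[q_1+\dots+q_n\to p]\,[q_{n+1}\leftrightarrow q_{n+2}]\cdots[q_{a-1}\leftrightarrow q_a]\,[p\to M].\tag{2}$$
The points $q_{n+1},\dots,q_a$ are general. With these points and $p$ fixed, the $2$-dimensional space $M$ is linearly general in $N_C|_p/N_{C\to p}|_p$.

(In [LV], each pair is joined by a conic through $p$. We break this conic into the chord and its tangent line at $p$.) We always take $x_i$ to be one of the nodes sent to $p$.

Successive projection from general points $p_1,\dots,p_k\in C$ filters $N_C$. The graded pieces are $k$ nonspecial line bundles of degree $\deg N_{C\to p}$, and $N_{\bar C}(\sum p_i)$, which has rank $a'=a-k$.

We will specialize $F$ so that the $i$th line bundle receives $t_i\in\{b-1,b\}$ modifications. We require that at most $\nu$ of the $t_i$ equal $b$, and at most $a-\nu$ equal $b-1$. The last quotient $Q$ then has relative slope in $[b-1,b]$. By Lemma 2.3, it will suffice to show that $Q$ is Hermite.

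**Case 1: $h\ge2$.** If $h\le a/2$, take $k=h$ and assign one secant to each $p_i$. Otherwise take $k=\lfloor h/2\rfloor$ and assign two or three.

Let $\min(k,\nu)$ of the $t_i$ equal $b$, and let the others equal $b-1$. All $t_i$ are at least $3$, because $b=3$ forces $h=2$ and $\nu\ge4$.

Apply (2) at $p_i$ to the secants assigned to it. Choose values $n\le a-2$ that sum to $t_i$ or $t_i-1$. In the second case, take one pair from a secant assigned to $p_{i+1}$ (indices modulo $k$), and put one of its two points at $p_i$. This supplies the missing modification towards $p_i$. It also gives a modification $[p_i\to q]$, with $q$ general.

**Case 2: $h=1$, and either $a$ is even or $b\ge3$.** Take $k=1$. Apply (2) with the value $n\in\{b-1,b\}$ that is congruent to $a$ modulo $2$. This choice is allowed unless $\nu=a$ and $n=b-1$. But $\nu=a$ means $a(b-1)=4g_0+2$, which forces $b\equiv a\pmod 2$.

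**Case 3: $h=1$, $a$ is odd, and $b=2$.** Write the nodes of $R_1$ as $p_1,p_2,\dots,p_r,q$, where the $p_i$ are general and $x_1=p_1$. Degenerate $R_1$, inside Kapranov's family over $\overline M_{0,r+1}$ [K], to a tree containing:

- the chords $\overline{p_1p_2},\ \overline{p_3p_4},\ \dots$;
- a line joining $q$ to a third point of $\overline{p_1p_2}$.

Project from $p_1$ and $p_2$, so that $k=2$. The first line bundle receives the modification at $p_2$. The second receives those at $p_1$ and $q$. Thus $(t_1,t_2)=(1,2)$. This is allowed because $T$ is odd, so $\nu<a$.

In every case, $Q$ is a twist of $N_{\bar C}$ modified by some number $\ell$ of general pairs, and at the centres $p_i$ by the spaces $M$ and the directions $q$. These last modifications involve at most $7<a'$ dimensions at each centre.

The remaining pairs and the twist do not depend on the parameters that make the spaces $M$ linearly general. So Lemma 2.1 removes the spaces $M$, and then the directions $q$, at the cost of also considering twists by the $p_i$.

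We are reduced to Proposition 4.1, and we check its hypothesis. We have $a'\ge31$ and $4g_0+2\ell\le a'b$. If $2g_0<a'$, then
$$b\le h+13<a'/2+13\le a'-2.$$
So the proposition applies, and $F$ is Hermite.

### 5.3. Canonical curves of even genus

Degenerate to $A\cup R$, where $A$ is an elliptic normal curve and $R$ is a full secant. We use two results of [LV]. First, by Proposition 13.7,
$$N_{A\cup R}|_R\simeq\mathcal O(r+3)\oplus\mathcal O(r+2)^{r-3}\oplus\mathcal O(r+1).$$
Second, by Proposition 13.11 and Lemmas 13.9 and 13.10, the following holds for odd $r\ge9$. Enlarge $N_A[\to R]$ by one dimension at one point, and shrink it by one dimension at another. Then the resulting bundle satisfies interpolation.

Apply Lemma 2.4 with weights of sum $r+2$. On $R$ we get $\mathcal O(1)\oplus\mathcal O^{r-3}\oplus\mathcal O(-1)$.

Scale the gluings at the nodes by $(1,\epsilon,\epsilon^2,\dots,\epsilon^2)$, and let $\epsilon\to0$. The space of values of sections on $R$ tends to the direct sum of a hyperplane at the first node and a line at the second.

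So $h^0$ is bounded by that of a twist of a bundle of the above kind, with the same Euler characteristic. Since $A$ is elliptic, this twist is natural for general $p_0$ and $n\ge1$. Also $H^1(N)=0$ by §2.2. This completes the proof of Theorem 1.3. ∎

## 6. Beyond the Brill–Noether range

In this section $r\ge4$, and the characteristic is arbitrary.

### 6.1. Cells

A bundle $F$ of rank $a$ is *good of index $\nu\ge2$* if:

- $F$ is Hermite and $\chi(F)=a\nu$;
- for general $D$ of degree $\lceil\nu/2\rceil$, we have $H^1(F(-D-x))=0$ for every point $x$.

Let $z,z'$ be the first two coordinate points of $\mathbb P^r$, and let $H,H'$ be the opposite coordinate hyperplanes. Consider a smooth nondegenerate curve $C$, with disjoint sets $\Gamma\subset C\cap H$ and $\Gamma'\subset C\cap H'$ of $n$ transverse intersection points each. Assume the tangent lines at these points miss $z$ and $z'$. Put
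$$N^+=N_C[\Gamma\to z][\Gamma'\to z'],\qquad E=N^+(-\Gamma),\qquad E'=N^+(-\Gamma').$$

We call $C$ a *cell of type $(e,n)$* if $N_C$, $E$ and $E'$ are good, and $E$ has index $e$. Then $E'$ also has index $e$, and $N_C$ has index
$$\nu=e+(a-2)n/a.$$
The markings follow any deformation of $C$. So we may assume that a cell is general in its component of the Hilbert scheme.

**Lemma 6.1.** *There is a cell of type $(a^2+2,\,a)$.*

*Proof.* Let $C$ be a general rational curve of degree $a(a-1)+1$, let $z,z'$ be general points, and put $c=a^2+a-1$. By the theorem of [LV], applied to $C$ and to its projection from $z$,
$$N_C\simeq\mathcal O(c)^a,\qquad N_C/N_{C\to z}\simeq\mathcal O(c+2)^{a-1}.$$

Suppose $F\supset N_C$ is isomorphic to $\mathcal O(c')^a$, with $c'\le c+1$. No nonzero map $F\to\mathcal O(c')$ kills $N_{C\to z}$. So the fibres of $N_{C\to z}$ at $a$ general points form a basis in the trivialization of $F(-c')$. Modifying at these points gives $\mathcal O(c'+1)^a$.

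Apply this first to $z$ and then to $z'$. For general sets $\Gamma,\Gamma'$ of $a$ points, we get $N^+\simeq\mathcal O(c+2)^a$. Take $H=\langle\Gamma,z'\rangle$ and $H'=\langle\Gamma',z\rangle$, and change coordinates. ∎

**Lemma 6.2.** *Given cells of types $(e_1,n_1)$ and $(e_2,n_2)$, and $u\ge1$ with $2au\le\min(e_1,e_2)$, there is a cell of type $(e_1+e_2-(a-2)u,\ n_1+n_2)$.*

*Proof.* Use Lemma 2.5 to join the two cells $X$ and $Y$ at $au$ points, and smooth the union. Let $F$ be any of the three bundles. Let $\nu_1,\nu_2$ be the indices of the corresponding bundles on $X$ and $Y$.

Choose weights of sum $\nu_2+u$. By Lemma 2.2, $Y$ is absorbed and $F$ is Hermite on the smoothing. Its index is $\nu_1+\nu_2-(a-2)u$.

Let $D_1\subset X$ and $D_2\subset Y$ be general, of degrees $\lceil\nu_1/2\rceil$ and $\lceil\nu_2/2\rceil$. Since $\lceil\nu_2/2\rceil+au\le\nu_2$, we have $H^1(F|_Y(-D_2-X\cap Y))=0$. Hence $F(-D_1-D_2)$ has no $H^1$ and is generated by global sections along $X$. By symmetry it is also generated along $Y$. Both properties persist under smoothing. ∎

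Join $a-2$ copies of the first cell, one at a time, with $u=1$. This makes $e$ divisible by $a-2$.

Then repeatedly join the cell to a copy of itself, with $u=\lfloor e/2a\rfloor$. Each step preserves the divisibility, does not decrease $e$, and multiplies $e/n$ by at most $23/24$. After $O(\log r)$ steps we have $n\ge54e$.

Fix the resulting cell, of degree $d_1$ and genus $g_1$, and put $m=ae/(a-2)$. Then
$$6m\le\nu,\qquad\chi(E)=(a-2)m,\qquad\chi(d_1,g_1)=(a-2)(m+n).\tag{3}$$
All these numbers are bounded by a polynomial in $r$.

### 6.2. Chains

Fix $L\ge3$, and choose $\lambda\in K^\times$ of order much larger than $L$. Let $\gamma$ and $\gamma'$ multiply the first and second coordinate, respectively, by $\lambda$. Put
$$\phi_i=\gamma^{\lceil i/2\rceil}\gamma'^{\lfloor i/2\rfloor}.$$

Apply Lemma 2.5 to two copies $X,Y$ of our cell, with $3m$ points. We make $Y$ meet each of $X$, $\gamma X$ and $\gamma'X$ in $m$ points, and miss all other translates of $X$ that occur below. For $-2\le j\le L+2$, define $C_j$ by
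$$C_{2i}=\phi_iX,\qquad C_{2i+1}=\phi_iY.$$

For fixed $\phi\ne1$, a general projective translate of $X$ satisfies $X\cap\phi X\subset\operatorname{Fix}(\phi)$. This follows by counting dimensions, since $PGL_{r+1}$ is $2$-transitive. The same holds for $Y$. For $|i-i'|\ge2$, the fixed locus of $\phi_i^{-1}\phi_{i'}$ has codimension at least $2$. So the only intersections are the following:

- $C_j$ meets $C_{j+1}$ in $m$ points.
- $C_j$ meets $C_{j+2}$ in its whole section by $H$ or $H'$. At these points the two tangent lines span a plane through $z$ or $z'$, respectively.

Glue $C_j$ to $C_{j+1}$ at all $m$ points. Glue $C_j$ to $C_{j+2}$ only along the translate of $\Gamma$ or $\Gamma'$.

Now discard the two outermost curves at each end. At each of the $s=2(2n+m)$ nodes so freed, attach a *tail*. This is a general rational normal curve of degree $a$ with the same tangent line as the discarded branch. We obtain an unramified map $f\colon Z\to\mathbb P^r$ from a nodal curve.

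Order the components of $Z$: first the left tails, then $C_0,\dots,C_L$, then the right tails. For a component $W$, let $W^-$ and $W^+$ be its nodes with earlier and later components.

Each bundle $N_f|_{C_j}(-C_j^\pm)$ is a copy of $E$ or $E'$, modified at $2m$ general points in general directions and twisted down by $m$ of them. Its Euler characteristic is $0$ by (3). Lemma 2.2 therefore gives
$$N_f|_{C_j}(-C_j^-)\ \text{ and }\ N_f|_{C_j}(-C_j^+)\ \text{ are acyclic.}\tag{4}$$
For a tail $W$, we have $H^1(N_f|_W(-W^\pm))=0$.

**Proposition 6.3.** *A general deformation of $f$ embeds a smooth curve $C^*$. For $s$ general points $q_i$ and general directions $t_i$, we have $H^1(N_{C^*}(-2\sum q_i))=0$. Moreover, for suitable $w_i>0$, the bundle $N_{C^*}[q_1\to t_1]\cdots[q_s\to t_s](-\sum w_iq_i)$ is acyclic.*

*Proof.* Filter $N_f$ by successive restriction to the components. The graded pieces are $N_f|_W(-W^-)$. Hence $H^1(N_f)=0$, and the deformation space of $f$ is smooth.

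Put one point $q_i$ on each tail. Take $w_i=r+2$ on the left tails and $w_i=r+1$ on the right tails. Both cohomological claims follow from (4) and Lemma 3.3.

*Smoothing.* Cut the order at any place, and let $S$ be the set of nodes joining the two parts. Filter the later part forwards and the earlier part backwards. By (4), the kernel of $N_f\to N_f|_S$ has no $H^1$. So $H^0(N_f)\to N_f|_S$ is surjective. Every node belongs to some such $S$, so a general deformation smooths every node.

*Embedding.* Let $x\in C_j$ and $x'\in C_{j+2}$ be unglued points with the same image. We construct a section of $N_f$ that separates them.

Take the zero section on $C_j$. On $C_{j+2}$, choose a section vanishing at the nodes with $C_j$, whose value at $x'$ leaves the plane spanned by the two tangent lines. This is possible because $E$ and $E'$ are good.

On $C_{j+1}$, choose a section with the required values at its $2m$ nodes with $C_j$ and $C_{j+2}$. This is possible because $2m\le\nu$.

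The rest of $Z$ is the disjoint union of an earlier part and a later part. Filtering these backwards and forwards, we see that our section extends to $Z$.

Thus the double point persists only on a proper closed subset of the deformation space. There are finitely many double points, and $f$ is unramified. So a general deformation is an embedding. ∎

### 6.3. Proof of Theorem 1.4

Increasing $L$ by one raises the degree of $C^*$ by $d_1$, and raises its genus by $g_2=g_1+m+n-1$. By (3), it leaves $\chi^*=\chi(N_{C^*})$ unchanged. Let $g^*$ be the genus of $C^*$ for $L=3$.

Suppose $\chi(d,g)\ge c(r)$. If $g<g^*+s$ and $c(r)$ is large enough, then $\rho\ge0$ and $d\ge r^5$. So Theorem 1.3(2) applies.

Otherwise choose $L$ so that
$$g'=g-g(C^*)-s+1\in[1,g_2],$$
and put $d'=d-\deg C^*$. Then
$$\chi(d',g')=\chi(d,g)-\chi^*+(r-3)s.$$
For $c(r)$ large enough, Theorem 1.3(2) gives a BN-curve $A$ of type $(d',g')$ with $N_A$ Hermite and $\chi(N_A)\ge a(2s+g')$.

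Then $H^1(N_A(-D))=0$ for general $D$ of degree $2s$ supported with any multiplicities at general points. Also $H^1(N_A(-D))=0$ for every $D$ of degree $s+1$, since $(s+1+g')p-D$ is equivalent to an effective divisor. So Lemma 2.5 lets us join $A$ to $C^*$ at $s$ points.

By Proposition 6.3, the curve $C^*$ is absorbed. By Lemma 2.2, the bundle remaining on $A$ is Hermite. A general smoothing of $A\cup C^*$ is therefore a nondegenerate curve of degree $d$ and genus $g$ with Hermite normal bundle.

Every lower bound imposed on $c(r)$ is polynomial in $r$. ∎
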